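\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[linktocpage=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\kk}{\Bbbk}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Inv}{\mathrm{Inv}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\af}{\alpha}
\newcommand{\bt}{\beta}
\newcommand{\dt}{\delta}
\newcommand{\kp}{\kappa}
\newcommand{\om}{\omega}
\newcommand{\mt}[1]{\text{\texttt{#1}}}

\begin{document}

\title[Shuffle Invariants and the Hughes Problem]{Shuffle Invariants and the Hughes Problem \\ for Two-Generator Groups}
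\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every prime $p\ge 11$ we construct a two-generator finite $p$-group of exponent $p^2$ in which all elements outside the Frattini subgroup have order $p$. Together with Khukhro's example for $p=7$, this shows that the Hughes conjecture fails among two-generator $p$-groups for every $p\geq 7$. The groups have class $2p$, which is the least possible. For the same primes we prove that the Lie ring of the two-generator Burnside group of exponent $p$ has a relation of degree $2p$ which does not follow from the $(p-1)$-Engel identity. Both results come from one $\SL_2$-invariant element of the shuffle algebra on two letters. It is obtained by a triangularity argument which is uniform in $p$.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

\subsection{}
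The Hughes subgroup $H_p(G)$ of a group $G$ is generated by the elements whose order is different from the prime $p$. Hughes \cite{Hu} asked in 1957 whether a non-trivial Hughes subgroup always has index $1$ or $p$. The answer is positive for $p=2$ and for $p=3$ \cite{SS}, for finite groups which are not $p$-groups \cite{HT}, for finite metabelian $p$-groups \cite{HK}, and for finite $p$-groups of class at most $2p-2$ \cite{Mac}. Wall \cite{Wa1} found a counterexample with three generators for $p=5$. Through the work of Wall and Khukhro \cite{Wa2,Kh1} and of Havas and Vaughan-Lee \cite{HV}, counterexamples are known for $5\le p\le 19$, each prime requiring its own calculation.

These examples are tied to a question about Burnside groups. The graded Lie ring of a group of exponent $p$ has characteristic $p$ and satisfies the $(p-1)$-Engel identity, and Sanov \cite{Sa} showed that for the free Burnside groups there are no further relations in degrees up to $2p-2$. It was natural to ask whether there are any at all. Wall \cite{Wa2} found a multilinear identity of degree $2p-1$, and the three-generator counterexamples exist when this identity does not follow from the Engel identity \cite{Kh1}.

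The case of two generators is more delicate. A two-generator counterexample must have \emph{all} elements outside its Frattini subgroup of order $p$, so the elements of larger order have to be found in the commutator subgroup; they cannot be supplied by an extra generator. Likewise, a relation which is new in many variables need not be new in two. This happens for $p=5$, where the Lie ring of the two-generator Burnside group is the free $4$-Engel Lie algebra of rank two \cite{HWW}. For $p=7$, on the other hand, Khukhro \cite{Kh2} obtained a new relation in two generators and a two-generator counterexample; see also \cite{HV,OV}. To our knowledge, neither question had been answered for more than finitely many primes.

\subsection{}
We answer both questions for all $p\ge 11$. Write $\Phi(G)$ for the Frattini subgroup of $G$, and $[a,b]=a^{-1}b^{-1}ab$.

\begin{thm}\label{T:group}
Let $p\ge 11$ be a prime. There is a finite $p$-group $G=\langle a,b\rangle$ of class $2p$ such that every element outside $\Phi(G)$ has order $p$, while $[a,b]$ has order $p^2$. In particular, $H_p(G)=\Phi(G)=G'$ is non-trivial and has index $p^2$.
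\end{thm}

Let $F$ be the free group of rank two, let $B(2,p)=F/F^p$, and let $L$ be the free Lie ring of rank two. The graded Lie ring $L(B(2,p))$ of the lower central series is a quotient of $L/pL$.

\begin{thm}\label{T:Lie}
Let $p\ge 11$ be a prime. The kernel of $L/pL\to L(B(2,p))$ contains an element of degree $2p$ which does not belong to the $(p-1)$-Engel ideal.
\end{thm}

Combined with \cite{Kh2}, Theorem~\ref{T:group} gives two-generator counterexamples for every $p\ge7$. Combined with \cite{HWW,Kh2}, Theorem~\ref{T:Lie} shows that, for $p\geq5$, the Lie ring $L(B(2,p))$ is a free $(p-1)$-Engel Lie algebra only when $p=5$. Our argument does not itself cover $p=7$. It also leaves open whether a non-trivial Hughes subgroup can have index $p^3$ (cf. \cite{Kh3}).

Instead of computing in a free Lie algebra, we work in its dual. We construct a linear form $\Theta$ on words of length $2p$ in two letters which vanishes modulo $p$ on the Engel ideal, but not on the $p$-th powers of group elements. We take $\Theta$ invariant under $\SL_2$. In degree $2p$ this symmetry reduces the Engel condition to a condition on one commutative polynomial attached to $\Theta$. That polynomial is multiplicative for the shuffle product, so it can be controlled through eleven explicit invariants of degree at most ten. The remaining linear system is triangular, and exactly one of its diagonal entries is divisible by $p$. This entry produces the new relation.

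The tools are classical: the Magnus embedding \cite{MKS} and the shuffle algebra \cite{Re}. The $\SL_2$-invariants in the shuffle algebra were studied by Diehl and Reizenstein \cite{DR} as invariants of paths. The idea of passing between new Lie relations and counterexamples to the Hughes conjecture is due to Wall and Khukhro, although we prove both theorems directly.

\subsection{}
In Section~\ref{S:Shuffle} we fix notation and attach two polynomials $K(\varphi)$ and $J(\varphi)$ to an invariant $\varphi$.

In Section~\ref{S:Matchings} we compute these polynomials for some small invariants, and deduce that the image of $K$ contains a large explicit subspace (Proposition~\ref{P:image}).

Section~\ref{S:Theta} contains the triangularity argument and the construction of $\Theta$ (Theorem~\ref{T:Theta}).

In Section~\ref{S:Power} we evaluate $\Theta$ on $p$-th powers in $F$. Theorems~\ref{T:group} and \ref{T:Lie} are proved in Section~\ref{S:Proofs}.

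\smallskip
Throughout, $p\ge11$ is a prime, $n=p-1$, and $\kk=\Z_{(p)}$.

%%%%%%%%%%%%%%%%%%%%
\section{Invariants in the Shuffle Algebra}\label{S:Shuffle}

In this section we recall the Magnus embedding and the shuffle product, and we introduce the maps $K$ and $J$.

\subsection{The Magnus Embedding}
Let $F=\langle a,b\rangle$ be free, with lower central series $\gamma_m(F)$. We regard $F$ as a group of units in $\Q\langle\!\langle x,y\rangle\!\rangle$ by setting $a=e^x$ and $b=e^y$, and we regard $L$ as the Lie ring generated by $x$ and $y$. The following facts are standard \cite[Chapter 5]{MKS}. For $g\in F$, the series $\log g$ is a Lie series. We have $g\in\gamma_m(F)$ if and only if $g-1$ has no terms of degree less than $m$. Taking the term of degree $m$ identifies $\gamma_m(F)/\gamma_{m+1}(F)$ with the degree $m$ part of $L$.

We write
\[
\log g=\xi(g)\,x+\eta(g)\,y+A(g)\,[x,y]+\cdots .
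\]
Then $\xi,\eta:F\to\Z$ are homomorphisms, $A(g)\in\frac12\Z$, $A([a,b])=1$, and
\begin{equation}\label{E:area}
A(gh)=A(g)+A(h)+\tfrac12\big(\xi(g)\eta(h)-\eta(g)\xi(h)\big).
\end{equation}

\subsection{The Shuffle Product}
A \textbf{form} is a linear form on $\Q\langle x,y\rangle$ which vanishes on all sufficiently long words. It extends to power series with coefficients in any commutative $\Q$-algebra. The product of forms is the shuffle product, dual to the coproduct for which $x$ and $y$ are primitive \cite[Chapter 1]{Re}. Thus, if $g,g'$ are products of exponentials of Lie series and $\ell$ is a Lie series, then
\begin{equation}\label{E:shuffle}
\begin{aligned}
(\varphi\varphi')(g)&=\varphi(g)\,\varphi'(g),\\
(\varphi\varphi')(g\ell g')&=\varphi(g\ell g')\,\varphi'(gg')+\varphi(gg')\,\varphi'(g\ell g').
\end{aligned}
\end{equation}

The group $\SL_2$ acts by linear substitutions of $x$ and $y$. Let $\Inv_k$ be the $\kk$-module of $\SL_2$-invariant forms which take values in $\kk$ on words and are supported on words of length $2k$. Such a form vanishes on a word unless each letter occurs exactly $k$ times. We have $\Inv_k\Inv_j\subset\Inv_{k+j}$.

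Let $\ell$ be a Lie series with linear term $x$. Every term of $\ell$ involves $x$, and the part of $\ell$ which has degree one in $x$ is
\begin{equation}\label{E:f}
f(\ad y)\,x,\qquad f(u)=1+f_1u+f_2u^2+\cdots,
\end{equation}
where $f_i$ is the coefficient of the word $y^ix$ in $\ell$.

\begin{lem}\label{L:extremal}
Let $\varphi\in\Inv_k$.
\begin{enumerate}
\item If $\ell$ is a Lie series with linear term $x$, then $\varphi(\ell^k)=\varphi\big((f(\ad y)x)^k\big)$.
\item If $\ell$ is any Lie series over $\Q$, then $\varphi(\ell^m)=0$ for $m>k$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows by counting the letters $x$. In (2), invariance allows us to assume that the linear term of $\ell$ is a multiple of $x$. Then each word in $\ell^m$ contains $x$ at least $m$ times.
\end{proof}

\subsection{The Maps $K$ and $J$}
Let $\af,\bt,z,\kp_2,\kp_3,\ldots$ be commuting variables, with $\af,\bt,z$ of degree $1$ and $\kp_e$ of degree $e$. Put
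\[
f^0(u)=\exp\Big(\sum_{e\ge2}\kp_eu^e\Big)=\sum_{j\ge0}m_j\frac{u^j}{j!},
\qquad \ell_0=f^0(\ad y)\,x .
\]
In particular $m_0=1$, $m_1=0$, $m_2=2\kp_2$ and $m_3=6\kp_3$. For $\varphi\in\Inv_k$ define
\[
K(\varphi)=\varphi\big(e^{\af y}\,e^{\ell_0}\,e^{\bt y}\big),
\qquad
J(\varphi)=\varphi\big(e^{\af y}\cdot e^{zy}xe^{-zy}\cdot e^{\ell_0}\,e^{\bt y}\big).
\]
Both are homogeneous polynomials of degree $k$. By \eqref{E:shuffle},
\begin{equation}\label{E:KJ}
K(\varphi\varphi')=K(\varphi)K(\varphi'),\qquad
J(\varphi\varphi')=J(\varphi)K(\varphi')+K(\varphi)J(\varphi').
\end{equation}
Let $\E$ be the map which is linear over $\Q[\af,\bt,\kp_2,\kp_3,\ldots]$ and sends $z^j$ to $m_j$. It sends $e^{zy}xe^{-zy}$ to $\ell_0$. Since $\varphi$ has degree $k$ in $x$, we obtain
\begin{equation}\label{E:EJ}
\E\,J(\varphi)=k\,K(\varphi),\qquad k!\,K(\varphi)=\varphi\big(e^{\af y}\,\ell_0^k\,e^{\bt y}\big).
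\end{equation}

Let $\A=\bigoplus_kK(\Inv_k)$. By \eqref{E:KJ} this is a graded $\kk$-algebra. We set
\[
\dt=\bt-\af,\qquad \tau=\af+\bt,\qquad q=\af\bt+6\kp_2,
\]
so that
\begin{equation}\label{E:tau}
\tau^2=\dt^2+4q-24\kp_2 .
\end{equation}
Let $\iota$ be the involution which fixes $\dt$ and all $\kp_e$ and sends $\tau$ to $-\tau$. Equivalently, $\iota(\af)=-\bt$ and $\iota(\bt)=-\af$.

\begin{lem}\label{L:iota}
The algebra $\A$ is stable under $\iota$. Hence it contains the odd part $\frac12(P-\iota P)$ of each of its elements $P$.
\end{lem}

\begin{proof}
Reversal of words preserves $\Inv_k$ and multiplies $(\ad y)^ex$ by $(-1)^e$. Its effect on $K(\varphi)$ is therefore to interchange $\af$ and $\bt$ and to replace $\kp_e$ by $(-1)^e\kp_e$. By homogeneity the result is $(-1)^k\iota K(\varphi)$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%
\section{Computations with Matchings}\label{S:Matchings}

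In this section we evaluate $K$ and $J$ on some invariants of small degree. None of these computations depends on $p$.

\subsection{Matchings}
A string of $k$ matched pairs of brackets defines an element of $\Inv_k$, as follows. Its value on a word of length $2k$ is a product over the pairs of brackets. A pair contributes $1$ if the letters in its two positions are $x,y$ in this order, $-1$ if they are $y,x$, and $0$ otherwise. This form is a product of determinants, so it is invariant.

To evaluate it, we encode the word $y^{i_0}xy^{i_1}\cdots xy^{i_k}$ by the monomial $t_0^{i_0}t_1^{i_1}\cdots t_k^{i_k}$. If the letters $y$ occupy the positions $c_1<\cdots<c_k$, this monomial is $t_{c_1-1}t_{c_2-2}\cdots t_{c_k-k}$. A matching thus becomes a signed sum of $2^k$ coefficient extractions, one for each choice of a position in every pair. For example,
\[
\mt{()()}=[t_1t_2]-[t_1^2]-[t_0t_2]+[t_0t_1].
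\]
In this encoding, $k!\,K(\varphi)$ is the value of $\varphi$ on
\begin{equation}\label{E:gen}
\exp\Big(\af t_0+\bt t_k+\sum_{e\ge2}\kp_e\sum_{i=1}^k(t_{i-1}-t_i)^e\Big).
\end{equation}
In the example, the four coefficients of \eqref{E:gen} are $-2\kp_2$, $2\kp_2$, $\af\bt$ and $-2\kp_2$, which gives $-\af\bt-6\kp_2$. The same expansion yields Table~1.

\begin{center}
\vspace{.3cm}
Table 1: Values of $K$ on matchings

\vspace{.2cm}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c|l|l|}\hline
 & matching & $k!\,K$\\ \hline\hline
$\mu_1$ & \mt{()} & $\dt$\\
$\mu_2$ & \mt{()()} & $-q$\\
$\mu_3$ & \mt{()()()} & $-6\kp_3-6\dt\kp_2$\\
$\mu_4$ & \mt{(()())} & $12\kp_3-6\dt\kp_2$\\
$\mu_5$ & \mt{(())()} & $\frac12\af^2\bt+(7\bt-2\af)\kp_2$\\
$\mu_6$ & \mt{()()()()} & $6q\kp_2-6\dt\kp_3$\\
$\mu_7$ & \mt{()(())()} & $32\kp_2^2-8q\kp_2$\\
$\mu_8$ & \mt{(())()()} & $-44\kp_2^2-10\kp_4-(3\af^2+2\af\bt)\kp_2$\\
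$\mu_9$ & \mt{(()())()} & $32\kp_2^2+10\kp_4+(\af^2+6\af\bt)\kp_2+12\bt\kp_3$\\
$\mu_{10}$ & \mt{()(())()()} & $\af(50\kp_2^2+10\kp_4)-16\bt\kp_2^2-12\kp_2\kp_3$\\
$\mu_{11}$ & \mt{(())()()()} & $12\af\kp_2^2-\bt(44\kp_2^2+10\kp_4)-3\af^2(\bt\kp_2+\kp_3)-42\kp_2\kp_3$\\ \hline
\end{tabular}
\vspace{.3cm}
\end{center}

\begin{rmk}
The table admits a quick check. For $\af=1$, $\bt=-1$ and $\kp_e=(-1)^{e-1}/e$, the series \eqref{E:gen} becomes $\prod_i(1+t_{i-1}-t_i)$, whose part of degree $k$ encodes $[y,x]^k$. Each entry must then specialize to $(-2)^c$, where $c$ is the number of outermost pairs of brackets, and it does.
\end{rmk}

We single out the invariants
\[
\om_1=\tfrac13(\mu_4-\mu_3)\in\Inv_3,\qquad
\om_2=4\mu_6+3\mu_7+\mu_1\om_1\in\Inv_4 .
\]

\begin{lem}\label{L:omega}
We have $K(\om_1)=\kp_3$ and $K(\om_2)=4\kp_2^2$. The polynomials $J(\om_1)$ and $J(\om_2)$ lie in $\kk[\af,\bt,z,\kp_2,\kp_3]$, and modulo $(\kp_2,\kp_3)$ they satisfy
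\[
J(\om_1)\equiv\tfrac1{12}\,z(\tau+z)(\tau+2z),\qquad
J(\om_2)\equiv\dt\,J(\om_1)-\tfrac1{12}\,\bt z^2(4z+3\af).
\]
\end{lem}

\begin{proof}
The values of $K$ are read off from Table~1. When all $\kp_e$ vanish, $(k-1)!\,J(\varphi)$ is the value of $\varphi$ on $\exp\big((\af+z)t_0-zt_1+\bt t_k\big)$. Only monomials in $t_0,t_1,t_k$ then matter. On these, $\mu_6$ is zero and
\[
\mu_3=[t_0t_1t_3]-[t_1^2t_3],\qquad
\mu_4=[t_0t_1^2]-[t_0^2t_1]-[t_1t_3^2],\qquad
\mu_7=[t_1^3t_4]-[t_0t_1^2t_4].
\]
The corresponding values are
\begin{gather*}
2J(\mu_3)=-\af\bt z-\tfrac32\bt z^2,\qquad
2J(\mu_4)=\tfrac12z(\af^2+\bt^2+3\af z+2z^2),\\
6J(\mu_7)=-\tfrac23\bt z^3-\tfrac12\af\bt z^2 .
\end{gather*}
Together with \eqref{E:KJ}, they give the two formulas when all $\kp_e$ are set to zero.

In degree at most $4$ all denominators are products of $2$ and $3$, so the coefficients lie in $\kk$. It remains to exclude a term $c\kp_4$ in $J(\om_2)$. We have just seen that $z^4$ does not occur in $J(\om_2)$, so $c$ is also the coefficient of $\kp_4$ in $\E J(\om_2)=16\kp_2^2$. Hence $c=0$.
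\end{proof}

\subsection{The Image of $K$}
Let $S=\kk[\af,\bt,\kp_2,\kp_3]$, and let $\mathfrak c\subset S$ be the ideal
\[
\mathfrak c=(\af\bt,\kp_2,\kp_3)=(q,\kp_2,\kp_3).
\]

\begin{prp}\label{P:image}
Every homogeneous element of $\mathfrak c$ of degree $4$, or of degree at least $6$, belongs to $\A$.
\end{prp}

\begin{proof}
By \eqref{E:tau} we have $S=S^+\oplus\tau S^+$, where $S^+=\kk[\dt,q,\kp_2,\kp_3]$. The ideal $\mathfrak c$ is spanned by the elements $P$ and $\tau P$, where $P$ is a monomial in $\dt,q,\kp_2,\kp_3$ which is not a power of $\dt$.

The rows $\mu_1,\ldots,\mu_4,\mu_6,\mu_7$ of Table~1 show that $\A$ contains
\begin{equation}\label{E:even}
\dt,\quad q,\quad \kp_3,\quad \dt\kp_2,\quad q\kp_2,\quad \kp_2^2 .
\end{equation}
The odd parts of the rows $\mu_5$, $\mu_8$, $\mu_9$ and $\mu_{10}+\mu_{11}$ are, respectively,
\[
\tfrac14\tau(q+4\kp_2),\qquad \tfrac32\tau\dt\kp_2,\qquad 6\tau\kp_3-\tfrac12\tau\dt\kp_2,\qquad
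\tfrac12\tau\kp_2(20\kp_2-3q)+\tfrac32\tau\dt\kp_3 .
\]
Put $\mathfrak a=\{P\in S^+\mid \tau P\in\A\}$, which is a module over $\A\cap S^+$. By Lemma~\ref{L:iota}, $\mathfrak a$ contains
\begin{equation}\label{E:odd}
q+4\kp_2,\quad \dt\kp_2,\quad \kp_3,\quad \kp_2(20\kp_2-3q).
\end{equation}

We first claim that $\A$ contains every monomial of $S^+$ other than $\kp_2$ and $\kp_2\kp_3$. Use \eqref{E:tau} to expand the elements $\tau^2(q+4\kp_2)^2$ and $\tau^2\kp_3^2$ of $\A$. Modulo the algebra generated by \eqref{E:even}, they are equal to $-384\kp_2^3$ and $-24\kp_2\kp_3^2$. So $\kp_2^3$ and $\kp_2\kp_3^2$ lie in $\A$, and the claim follows.

It remains to show that $\mathfrak a$ contains every monomial $P$ of degree $3$ or of degree at least $5$ which is not a power of $\dt$. By \eqref{E:odd}, $\mathfrak a$ contains $\kp_3$, $\dt\kp_2$ and $\dt q$. It also contains their products with $\kp_2$, because
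\[
4\kp_2\kp_3=\kp_3(q+4\kp_2)-q\kp_3,\qquad
4\dt\kp_2^2=\dt\kp_2(q+4\kp_2)-q\cdot\dt\kp_2,\qquad
\dt q\kp_2=q\cdot\dt\kp_2 .
\]
By the claim, $\mathfrak a$ therefore contains all monomials divisible by $\kp_3$, $\dt\kp_2$ or $\dt q$.

The monomials left are $P=q^i\kp_2^j$ with $i+j\ge3$. Since $q+4\kp_2\in\mathfrak a$, the claim gives $P\equiv(-4)^i\kp_2^{i+j}$ modulo $\mathfrak a$. Multiplying the last element of \eqref{E:odd} by $q$ and by $\kp_2^2$, we find that $-128\kp_2^3$ and $32\kp_2^4$ lie in $\mathfrak a$. Multiplication by powers of $\kp_2^2$ now gives all higher powers of $\kp_2$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%
\section{An Invariant of Degree $2p$}\label{S:Theta}

The aim of this section is the following theorem.

\begin{thm}\label{T:Theta}
There exists $\Theta\in\Inv_p$ such that $K(\Theta)=\bt\,m_{p-1}$.
\end{thm}

We will work with the $\kk$-module $\D=\{pK(\varphi)\mid\varphi\in\Inv_p\}$, and show that it contains $p\bt m_{p-1}$.

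\subsection{Half-Shuffles}
For a form $\om$ and a letter $c\in\{x,y\}$, let $\om_c$ be the form $w\mapsto\om(cw)$. Given $\varphi\in\Inv_k$ and $\om\in\Inv_j$ with $j\geq 1$, define $\varphi\triangleright\om$ by
\[
(\varphi\triangleright\om)_c=\varphi\,\om_c\qquad(c=x,y),
\]
with value $0$ on the empty word. This is the part of the shuffle product in which the first letter is given to $\om$. The construction commutes with linear substitutions, so $\varphi\triangleright\om\in\Inv_{k+j}$.

\begin{lem}\label{L:half}
Let $\varphi\in\Inv_k$ and $\om\in\Inv_j$ with $k+j=p$ and $j\geq1$, and suppose that $K(\om)$ does not depend on $\af$. Then $\D$ contains
\[
D(\varphi,\om):=j\,K(\varphi)\big|_{\af=0}\,K(\om)+\E\int_0^{-z}\frac{\partial K(\varphi)}{\partial\af}\,J(\om)\,d\af .
\]
\end{lem}

\begin{proof}
Put $\chi=\varphi\triangleright\om$, and write $'$ for $\partial/\partial\af$. Differentiation in $\af$ places a letter $y$ at the front of the series defining $K$ and $J$. Since $\chi_y=\varphi\,\om_y$, the second rule in \eqref{E:shuffle} gives
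\[
J(\chi)'=K(\varphi)\,J(\om)'+J(\varphi)\,K(\om)'=K(\varphi)\,J(\om)'.
\]
For $\af=-z$, the series defining $J$ equals $x\cdot e^{-zy}e^{\ell_0}e^{\bt y}$. Since $\chi_x=\varphi\,\om_x$, the first rule in \eqref{E:shuffle} gives $J(\chi)=K(\varphi)J(\om)$ at $\af=-z$. Integration by parts yields
\[
J(\chi)=K(\varphi)J(\om)-\int_0^\af K(\varphi)'J(\om)\,d\af+\int_0^{-z}K(\varphi)'J(\om)\,d\af .
\]
Now apply $\E$. By \eqref{E:EJ} the left side becomes $pK(\chi)$. As $\E J(\om)=jK(\om)$ is independent of $\af$, the first two terms on the right combine to $jK(\varphi)|_{\af=0}K(\om)$.
\end{proof}

\subsection{Triangularity}
For $r\ge0$, let $\M_r$ be the $\kk$-span of the polynomials
\[
\rho\,\bt^l\,m_j\quad\text{of degree }p,\qquad l\ge0,\quad 2\le j\le p-2,
\]
where $\rho$ is a product of at least $r$ factors from $\{\kp_2,\kp_3\}$. Then $\M_0\supset\M_1\supset\cdots$, and $\M_r=0$ for large $r$.

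\begin{lem}\label{L:three}
Let $\rho$ be a product of exactly $r$ factors from $\{\kp_2,\kp_3\}$. Suppose that $\rho\af^i\bt^l$ has degree $p-3$, that $i\ge1$, and that $l\ge1$ if $r=0$. Then
\begin{equation}\label{E:three}
\rho\,\bt^l\Big(\frac{i+4}{(i+1)(i+2)}\,m_{i+3}+\frac{i+3}{i+1}\,\bt\,m_{i+2}+\bt^2m_{i+1}\Big)\in\D+\M_{r+1}.
\end{equation}
\end{lem}

\begin{proof}
By Proposition~\ref{P:image} there is $\varphi\in\Inv_{p-3}$ with $K(\varphi)=\rho\af^i\bt^l$. We compute $D(\varphi,\om_1)$. Its first term is zero. Note that $i\le p-4$ and that $J(\om_1)$ has degree at most $2$ in $\af$, so the integration introduces only denominators less than $p$. The terms of $J(\om_1)$ divisible by $\kp_2$ or $\kp_3$ then contribute to $\M_{r+1}$; here we use that the integral is divisible by $z$ and that $m_1=0$. For the remaining terms, Lemma~\ref{L:omega} and the substitution $\af=-zt$ give
\begin{align*}
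\int_0^{-z}i\af^{i-1}z(\tau+z)(\tau+2z)\,d\af
&=(-1)^iz^{i+1}\int_0^1it^{i-1}\big(\bt+(1-t)z\big)\big(\bt+(2-t)z\big)\,dt\\
&=(-1)^i\Big(\frac{i+4}{(i+1)(i+2)}z^{i+3}+\frac{i+3}{i+1}\bt z^{i+2}+\bt^2z^{i+1}\Big).
\end{align*}
Applying $\E$ proves the lemma.
\end{proof}

\begin{prp}\label{P:M}
We have $\M_0\subset\D$.
\end{prp}

\begin{proof}
It suffices to prove $\M_r\subset\D+\M_{r+1}$ for each $r$. Fix $\rho$ with exactly $r$ factors, and let $Y_j=\rho\bt^lm_j$, where $l$ is chosen to make the degree $p$. For $4\le j\le p-2$ we may apply \eqref{E:three} with $i=j-3$. Its leading coefficient is then a unit of $\kk$, so it expresses $Y_j$ through $Y_{j-1}$ and $Y_{j-2}$ modulo $\D+\M_{r+1}$. Hence we need only treat $Y_2$ and $Y_3$.

\medskip
\noindent\textbf{Case 1:} $r\ge1$. By Proposition~\ref{P:image} we can choose $\varphi$ with $K(\varphi)=\rho\bt^l$ of degree $p-3$. Then $D(\varphi,\om_1)=3\rho\bt^l\kp_3$, so $Y_3\in\D$. If $\kp_3$ divides $\rho$, the same argument applied to $\rho\kp_2/\kp_3$ shows that $Y_2\in\D$.

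Otherwise $Y_2=2\bt^l\kp_2^{r+1}$ with $l$ odd. If $l\ge3$, we choose $\varphi$ and $\om$ with
\[
K(\varphi)=\bt^{l-2}\kp_2^r,\qquad K(\om)=\bt^2\kp_2 .
\]
These have degrees $p-4\ge7$ and $4$, so Proposition~\ref{P:image} applies, and $D(\varphi,\om)=2Y_2$. If $l=1$, then $r-1=(p-5)/2\geq3$, and we choose $\varphi$ with $K(\varphi)=\bt\kp_2^{r-1}$. Then $D(\varphi,\om_2)=8Y_2$.

\medskip
\noindent\textbf{Case 2:} $r=0$. Let $i\in\{1,2\}$ and $l=p-4-i$. By Proposition~\ref{P:image} there are $\varphi\in\Inv_{p-4}$ and $\tilde\varphi\in\Inv_{p-3}$ with
\[
K(\varphi)=\af^i\bt^l,\qquad K(\tilde\varphi)=\af^i\bt^{l+1}-\frac{i}{i+1}\af^{i+1}\bt^l .
\]
Both vanish at $\af=0$, and $\partial_\af K(\tilde\varphi)=\dt\,\partial_\af K(\varphi)$. By Lemma~\ref{L:omega}, modulo $\M_1$ we have
\begin{align*}
D(\tilde\varphi,\om_1)-D(\varphi,\om_2)
&\equiv\frac{\bt^{l+1}}{12}\;\E\int_0^{-z}i\af^{i-1}z^2(4z+3\af)\,d\af\\
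&=\frac{(-1)^i}{12}\cdot\frac{i+4}{i+1}\;Y_{i+3}.
\end{align*}
Thus $Y_4$ and $Y_5$ lie in $\D+\M_1$. Now \eqref{E:three} with $i=2$ gives the same for $Y_3$, and then \eqref{E:three} with $i=1$ gives it for $Y_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Theta}]
Apply \eqref{E:three} with $\rho=1$, $i=p-4$ and $l=1$. The last two terms lie in $\M_0$, so Proposition~\ref{P:M} gives
\[
\frac{p}{(p-3)(p-2)}\,\bt\,m_{p-1}\in\D .
\]
Hence $p\bt m_{p-1}\in\D$, as required.
\end{proof}

%%%%%%%%%%%%%%%%%%%%
\section{The Power Map}\label{S:Power}

In this section we turn $\Theta$ into a homomorphism from $F^p$ to $\Fp$, and we compute its values on $p$-th powers. Congruences are taken modulo $p$.

\subsection{Powers of Lie Elements}

\begin{lem}\label{L:Theta}
The form $\Theta$ of Theorem~\ref{T:Theta} has the following properties.
\begin{enumerate}
\item It vanishes on every word which has $x^p$ or $y^p$ as a factor. Moreover, $\Theta(v^pw)=0$ for every $v\in\Q x+\Q y$ and every word $w$.
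\item If $\ell$ is a Lie series with linear term $x$, and $f$ is as in \eqref{E:f}, then
\[
\Theta(\ell^p)=-p!\,f_1\sum_{i=0}^{n}\frac{n!}{(n-i)!}(-f_1)^{n-i}f_i .
\]
\item For $\ell_1,\ldots,\ell_s\in L$, all coefficients of the polynomial $\Theta\big((t_1\ell_1+\cdots+t_s\ell_s)^p\big)$ lie in $p\kk$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{E:EJ} and Theorem~\ref{T:Theta},
\begin{equation}\label{E:value}
\Theta\big(e^{\af y}\ell_0^pe^{\bt y}\big)=p!\,\bt\,m_n .
\end{equation}
Setting all $\kp_e$ to zero gives $\Theta(y^ix^py^j)=0$ for all $i,j$. Thus $\Theta$ vanishes on all words with a factor $x^p$, and the rest of (1) follows by invariance.

For (2), specialize $\bt=-f_1$ and $\af=f_1$, and specialize the $\kp_e$ so that $f^0(u)=e^{\bt u}f(u)$. Then $f(\ad y)x=e^{\af y}\ell_0e^{\bt y}$. The formula follows from \eqref{E:value} and Lemma~\ref{L:extremal}(1).

For (3), put $\ell=tx+\sum_it_i\ell_i$, with linear term $cx+c'y$. The ring $R=\kk[t,t_1,\ldots,t_s]$ is a polynomial ring in $c,t_1,\ldots,t_s$. Some element of $\SL_2(R[c^{-1}])$ sends $cx+c'y$ to $x$. By invariance and (2), $\Theta(\ell^p)$ lies in $R\cap pR[c^{-1}]=pR$. Now put $t=0$.
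\end{proof}

\subsection{Powers of Group Elements}

\begin{prp}\label{P:theta}
We have $\Theta(g)\in\kk$ for all $g\in F$. Reduction modulo $p$ defines a homomorphism $\theta:F^p\to\Fp$, and
\[
\theta(g^p)=-A(g)\,\xi(g)^n\,\eta(g)^n\qquad\text{for all }g\in F.
\]
\end{prp}

\begin{proof}
Let $B$ be the quotient of $\Q\langle\!\langle x,y\rangle\!\rangle$ by the words which are longer than $2p$ or have a factor $x^p$ or $y^p$. Let $B_\kk\subset B$ be the $\kk$-span of the remaining words. By Lemma~\ref{L:Theta}(1), $\Theta$ descends to $B$. The images of $e^{\pm x}$ and $e^{\pm y}$ lie in $B_\kk$, so $F$ maps into $B_\kk$ and $\Theta(F)\subset\kk$.

Fix $g\in F$, write $\xi,\eta$ for $\xi(g),\eta(g)$, and let $v=\xi x+\eta y$. In $B_\kk/pB_\kk$ we have
\begin{equation}\label{E:frob}
g^p-1=(g-1)^p=v^p+(\text{terms of higher degree}).
\end{equation}
Hence, for $h\in F^p$, the image of $h-1$ has no terms of degree less than $p$, and its part of degree $p$ is a combination of elements of the form $v^p$. By Lemma~\ref{L:Theta}(1), $\Theta\big((h-1)(h'-1)\big)\equiv0$ for $h,h'\in F^p$. As $\Theta(1)=0$, this says that $\theta$ is a homomorphism.

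By \eqref{E:frob}, $\Theta(g^p)\equiv\Theta((g-1)^p)$. If $\xi\equiv\eta\equiv0$, the right side is congruent to $A(g)^p\,\Theta([x,y]^p)$, and this is congruent to $0$ by Lemma~\ref{L:Theta}(3).

Suppose now that $(\xi,\eta)\not\equiv(0,0)$. Choose $\sigma\in\SL_2(\kk)$ with $\sigma(v)=x$, and put $\ell=\sigma(\log g)$. By invariance and Lemma~\ref{L:extremal}(2),
\[
\Theta((g-1)^p)=\Theta((e^\ell-1)^p)=\Theta(\ell^p).
\]
We evaluate this by Lemma~\ref{L:Theta}(2). Since $\sigma$ fixes $[x,y]$, we have $f_1=-A(g)$. Write
\[
\sigma(x)=c_1x-\eta y,\qquad \sigma(y)=c_2x+\xi y,\qquad c_1\xi+c_2\eta=1 .
\]
Then $e^\ell=\sigma(g)=e^{v_1}\cdots e^{v_s}$, where each $v_j=r_jx+s_jy$ is one of $\pm\sigma(x),\pm\sigma(y)$. As every term of $\ell$ involves $x$, the number $f_i$ is also the coefficient of $y^ix$ in $e^\ell$. Therefore
\[
f_i=\sum_jr_j\sum_{k=0}^{i}\frac{(s_1+\cdots+s_{j-1})^{i-k}}{(i-k)!}\cdot\frac{s_j^k}{(k+1)!}.
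\]
This shows that $f_i\in\kk$ for $i<n$. For $i=n$, only the terms with $k=n$ can fail to lie in $\kk$, and
\[
p!\,f_n\equiv\sum_jr_js_j^n=\xi c_1\eta^n+\eta c_2\xi^n\equiv(c_1\xi+c_2\eta)\,\xi^n\eta^n=\xi^n\eta^n .
\]
Here we used that $n$ is even, and that $\xi^p\equiv\xi$ and $\eta^p\equiv\eta$. Lemma~\ref{L:Theta}(2) now gives
\[
\Theta(\ell^p)\equiv A(g)\,n!\,p!f_n\equiv-A(g)\,\xi^n\eta^n. \qedhere
\]
\end{proof}

\subsection{Lower Terms}
Three further homomorphisms are needed, and these are elementary.

\begin{lem}\label{L:lower}
There are homomorphisms $\psi_0,\psi_1,\psi_2:F^p\to\Fp$ which vanish on $F^p\cap\gamma_{2p}(F)$ and satisfy
\[
\psi_0(g^p)=A(g),\qquad\psi_1(g^p)=A(g)\,\xi(g)^n,\qquad\psi_2(g^p)=A(g)\,\eta(g)^n .
\]
\end{lem}

\begin{proof}
Since $A(g^p)=pA(g)$, and $\xi,\eta$ are divisible by $p$ on $F^p$, equation \eqref{E:area} shows that $\psi_0(h)=A(h)/p$ has the required properties.

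View a word $g$ in $a^{\pm1},b^{\pm1}$ as a lattice path starting at the origin, with $a$ a step to the right and $b$ a step up. For a function $P$ on $\Z$, let $\int_gP$ be the sum of $\pm P(X)$ over the vertical steps, where $X$ is the abscissa of the step and the sign is its direction. This depends only on $g\in F$. The coefficient of $x^jy$ in $g$ is $\int_gX^j/j!$. In particular,
\[
\textstyle\int_g1=\eta(g),\qquad \int_gX=A(g)+\frac12\xi(g)\eta(g).
\]
Let $P(X)=\lfloor(X+n/2)/p\rfloor$, and let $\psi_1(h)$ be the class of $\int_hP$ modulo $p$. For $h,h'\in F^p$ we have
\[
\textstyle\int_{hh'}P=\int_hP+\int_{h'}P+\xi(h)\eta(h')/p,
\]
so $\psi_1$ is a homomorphism. By Lucas' theorem $P(X)\equiv\binom{X+n/2}{p}$, which is a polynomial of degree $p$ in $X$. Hence $\psi_1$ vanishes on $F^p\cap\gamma_{2p}(F)$.

Finally, $\int_{g^p}P=\int_g\sum_{s=0}^{n}P(X+s\xi)$, where $\xi=\xi(g)$. If $p$ divides $\xi$, the inner sum is divisible by $p$. Otherwise the numbers $X+n/2+s\xi$ run through all residues, and the inner sum equals $X+n\xi/2\equiv X-\xi/2$. Thus $\psi_1(g^p)=A(g)\xi(g)^n$. To obtain $\psi_2$, interchange $a$ and $b$ and change the sign.
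\end{proof}

Put $\psi=\psi_0-\psi_1-\psi_2-\theta$. Proposition~\ref{P:theta} and Lemma~\ref{L:lower} give the following.

\begin{thm}\label{T:psi}
The homomorphism $\psi:F^p\to\Fp$ satisfies
\begin{equation}\label{E:psi}
\psi(g^p)=A(g)\big(1-\xi(g)^{p-1}\big)\big(1-\eta(g)^{p-1}\big)\qquad\text{for all }g\in F.
\end{equation}
It agrees with $-\theta$ on $F^p\cap\gamma_{2p}(F)$, and it vanishes on $F^p\cap\gamma_{2p+1}(F)$.
\end{thm}

%%%%%%%%%%%%%%%%%%%%
\section{Two-Generator Groups and the Engel Ideal}\label{S:Proofs}

In this section we deduce the two main theorems from Theorem~\ref{T:psi}.

\subsection{A Relator of Degree $2p$}
The next lemma uses the familiar fact that differences of polynomial maps descend the lower central series (cf. \cite{Le}).

\begin{lem}\label{L:relator}
There exists $h\in F^p\cap\gamma_{2p}(F)$ with $\psi(h)=1$.
\end{lem}

\begin{proof}
Give the variables $i,j,k$ the weights $1,1,2$. For $r\geq0$, let $\mathcal P_r$ be the set of maps $W:\Z^3\to F^p$ such that, for each $m\ge1$, the part of degree $m$ of the series $W(i,j,k)$ is a polynomial in $i,j,k$ of weighted degree at most $m-r$. Polynomials of negative degree are understood to be zero. The set $\mathcal P_0$ is closed under pointwise inversion, and it contains
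\[
W_0(i,j,k)=\big(a^ib^j[a,b]^k\big)^p .
\]
For one of the variables, of weight $d$, let $W^+$ be obtained from $W$ by increasing that variable by $1$. Put
\[
\partial W=W^+W^{-1}=1+(W^+-W)W^{-1}.
\]
The last expression shows that $\partial$ maps $\mathcal P_r$ to $\mathcal P_{r+d}$. Hence $\partial_i^n\partial_j^n\partial_kW_0\in\mathcal P_{2p}$, and its value $h$ at the origin lies in $F^p\cap\gamma_{2p}(F)$.

Since $\psi$ is a homomorphism, it turns each $\partial$ into an ordinary finite difference. By \eqref{E:area} and \eqref{E:psi},
\[
\psi(W_0)=\big(k+\tfrac12ij\big)(1-i^n)(1-j^n).
\]
Therefore $\psi(h)=(n!)^2=1$ in $\Fp$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Lie}]
Let $h$ be as in Lemma~\ref{L:relator}, and let $\bar h\in L$ be its term of degree $2p$. As $h\in F^p$, the element $\bar h$ maps to zero in $L(B(2,p))$. By Theorem~\ref{T:psi},
\[
\Theta(\bar h)=\Theta(h)\equiv-1 .
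\]

The Engel ideal of $L/pL$ is spanned by the linearized Engel elements
\[
\sum_{\pi\in S_{n}}[\ell_p,\ell_{\pi(1)},\ldots,\ell_{\pi(n)}],\qquad \ell_1,\ldots,\ell_p\in L,
\]
with left-normed brackets. In characteristic $p$, the bracket $[\ell',\ell,\ldots,\ell]$ with $n$ entries $\ell$ equals $\sum_{i=0}^n\ell^i\ell'\ell^{n-i}$. So the displayed element is the coefficient of $t_1\cdots t_p$ in $(t_1\ell_1+\cdots+t_p\ell_p)^p$. By Lemma~\ref{L:Theta}(3), $\Theta$ vanishes modulo $p$ on the Engel ideal. Hence $\bar h$ does not belong to it.
\end{proof}

\subsection{The Counterexamples}

\begin{proof}[Proof of Theorem~\ref{T:group}]
By \eqref{E:area}, the right side of \eqref{E:psi} is unchanged when $g$ is replaced by a conjugate. So $\psi$ is invariant under conjugation by $F$, and $\ker\psi$ is normal in $F$. Put
\[
G=F/(\ker\psi)\,\gamma_{2p+1}(F).
\]
Since $\psi$ vanishes on $F^p\cap\gamma_{2p+1}(F)$, the image of $F^p$ in $G$ is a central subgroup of order $p$. Let $\zeta$ be its generator with $\psi(\zeta)=1$. By \eqref{E:psi}, for $g\in F$ we have in $G$
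\[
g^p=\begin{cases}\zeta^{A(g)}&\text{if }\xi(g)\equiv\eta(g)\equiv0,\\ 1&\text{otherwise.}\end{cases}
\]

The group $G$ is nilpotent and is generated by two elements of order $p$, so it is a finite $p$-group. The maps $\xi,\eta$ identify $G/G'$ with $\Fp^2$, and thus $\Phi(G)=G'$. Every element outside $\Phi(G)$ has order $p$, and $[a,b]^p=\zeta$. Consequently $H_p(G)$ is a normal subgroup which is contained in $G'$ and contains $[a,b]$, so it equals $G'$. Lemma~\ref{L:relator} shows that $\zeta\in\gamma_{2p}(G)$. Hence the class of $G$ is exactly $2p$.
\end{proof}

\begin{rmk}
The class $2p$ cannot be lowered. Xing and Zheng \cite[Theorem 1.2(1)]{XZ} prove that if $p$ is odd and $G$ is a finite $p$-group of class at most $2p-1$, then the exponent of $G'$ divides that of $G/Z(G)$. Suppose that such a group has two generators and that $H_p(G)\ne1$ has index at least $p^2$. Then $H_p(G)\subset\Phi(G)=G'$. Pass to a quotient in which $G^p$ has order $p$, and is therefore central. In this quotient $G'$ has exponent $p$ by their theorem, and the elements outside $G'$ have order $p$. This contradicts $G^p\neq1$.
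\end{rmk}

\end{document}
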